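\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\tilde{\mathcal{F}}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}

\title{Topology of the phase tropical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dequantization of a one-parameter family $X_t$ of complex algebraic varieties converges to a phase tropical variety $\Phi$. Viro conjectured that in the non-singular case $\Phi$ is a topological manifold and the dequantization is an isotopy. A homeomorphism $X_t\cong\Phi$ is known for hypersurfaces. In this paper we prove the conjecture in every dimension and codimension: $\Phi$ is locally flat and ambient isotopic to $X_t$, both in an algebraic torus and in a smooth compact toric variety. The space $\Phi$ is a union of products $\mathring P_\sigma\times F_\sigma$ of open polyhedra and closed coamoebas. We describe their gluing by means of the universal and virtual spaces of parameters, which Buchstaber and Terzi\'c introduced for the orbit spaces of the Grassmann manifolds. For an arbitrary family with smooth initial degenerations this also gives a necessary and sufficient condition for the dequantization to be topologically trivial. As an application we obtain an explicit combinatorial model for the embedding of any smooth complete intersection in $\C P^n$.
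\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The algebraic torus $(\C^*)^n$ carries the homeomorphisms $D_h$, $h>0$, which raise the moduli of the coordinates to the power $h$ and keep their arguments. They commute with monomial maps, so they extend to any toric variety $Y$. Let $X_t\subset Y$ be a family of $d$-dimensional algebraic varieties whose equations are meromorphic in $t$ at $t=0$. For small $t>0$ put
\[
h=-1/\log t,\qquad \Phi_t=D_h(X_t).
\]
Denote by $\DD$ the closure of $\bigcup_{0<t\le\eps}\Phi_t\times\{t\}$ in $Y\times[0,\eps]$. The projection $\DD\to[0,\eps]$ is called the dequantization of the family. Its fiber $\Phi=\Phi_0$ is called the phase tropical, or complex tropical, variety. Such spaces appear in Mikhalkin's decomposition of hypersurfaces into pairs of pants~\cite{Mi} and in Viro's geometry over hyperfields~\cite{V1},~\cite{V2}. Even for a line in $(\C^*)^2$ the space $\Phi$ is not a smooth submanifold, and some arcs of $X_t$ are contracted to points in the limit.

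Viro~\cite{V2} conjectured that, nevertheless, a non-singular complex tropical variety is a topological manifold and that the dequantization joins it to the complex variety by an isotopy. Kerr and Zharkov~\cite{KZ} proved that $\Phi$ is homeomorphic to $X_t$ for hypersurfaces in $(\C^*)^n$, see also Kim and Nisse~\cite{KiN}. For a hyperplane an ambient isotopy was obtained by Zharkov~\cite{Z}, following his work with Ruddat~\cite{RZ}. These works use the fact that the closed coamoeba of a hyperplane is a polyhedron in the angular coordinates, which fails for general linear spaces. In higher codimension the closest result known to us is that of El Maazouz and Helminck~\cite{EH}, who recover the homotopy type of a variety by gluing coamoebas.

We call a family non-singular if its initial degenerations are linear up to an isogeny of the torus, see Definition~\ref{ns}. This includes the varieties in a torus whose tropicalization is smooth in the usual sense, that is, locally matroidal with all weights equal to one. Our main result proves Viro's conjecture for these families.

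\begin{thm}\label{main}
Let $Y$ be $(\C^*)^n$ or a smooth compact toric variety, and let $X$ be a non-singular family of dimension $d$ in $Y$. Then $\Phi$ is a locally flat topological submanifold of $Y$ of dimension $2d$. For small $\eps>0$ there is an isotopy of homeomorphisms $G_t:Y\to Y$, $0\le t\le\eps$, such that $G_0=\mathrm{id}$ and $G_t(\Phi)=\Phi_t$. In particular, $\Phi$ is ambient isotopic to $X_t$.
\end{thm}

Our approach comes from toric topology. Buchstaber and Terzi\'c~\cite{BT} presented the orbit space $G_{n,k}/T^n$ of a complex Grassmann manifold as a union of products $\mathring P_\sigma\times F_\sigma$ of open polytopes and spaces of parameters. These products do not themselves show how they are glued. The idea of~\cite{BT}, carried out there for $G_{5,2}$, is to record the limits of generic parameters in a compact universal space $\FF$. Each $F_\sigma$ is then replaced by a virtual space of parameters $\tilde F_\sigma\subset\FF$ which maps onto it, and the orbit space becomes a quotient of $\EE=\bigcup_\sigma\mathring P_\sigma\times\tilde F_\sigma$. For other torus actions see~\cite{SM}.

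A phase tropical variety in $(\C^*)^n$ is not an orbit space, but it has a decomposition of the same form, cf.~\cite{NS}. Here $P_\sigma$ are the cells of the tropical variety and $F_\sigma$ are the closed coamoebas of the initial degenerations $\ini_wX$. We take for $\FF$ the Kato--Nakayama space~\cite{KN} of the central fiber. The resulting space $\EE$ is a manifold homeomorphic to $X_t$, and $\DD$ is the mapping cylinder of the projection $H:\EE\to\Phi$. The study of $H$ leads to the following criterion, which applies to a larger class of families.

\begin{thm}\label{crit}
Let $X$ be a family of dimension $d$ in $(\C^*)^n$ all of whose initial degenerations are smooth. The following conditions are equivalent.
\begin{enumerate}
\item The dequantization $\DD\to[0,\eps]$ is a trivial bundle for small $\eps$.
\item For every $w\in\R^n$, every point of $\overline{\Arg(\ini_wX)}$ has arbitrarily small open neighborhoods $B\subset T^n$ such that $\ini_wX\cap\Arg^{-1}(B)$ is homeomorphic to $\R^{2d}$.
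\end{enumerate}
They hold for every non-singular family.
\end{thm}

Theorem~\ref{crit} does not describe the embedding of $\Phi$. For this purpose we use the virtual parameters once more. We show that for a linear space they certify that each point of $\Phi$ solves a Chebyshev approximation problem. It follows that $\Phi$ is the graph of a continuous map (Theorem~\ref{linear}), and this gives the local charts needed for Theorem~\ref{main}.

As a consequence we obtain a complex counterpart of the patchworking theorem for real complete intersections~\cite{St}.

\begin{cor}\label{ci}
Fix positive integers $d_1,\dots,d_c$, where $c\le n$. For each $i$ and each monomial $y^a$ of degree $d_i$ in $y_0,\dots,y_n$ choose $\zeta_{ia}\in S^1$ and $\nu_{ia}\in\Z$. Assume that $(\nu_{ia})$ avoids a certain finite union of hyperplanes. Then every smooth complete intersection of multidegree $(d_1,\dots,d_c)$ in $\C P^n$ is ambient isotopic to the set of those $y\in\C P^n$ which satisfy the following condition: for each $i$, zero belongs to the convex hull of the numbers of largest modulus among $\zeta_{ia}e^{-\nu_{ia}}y^a$.
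\end{cor}

\section{Families of varieties and their dequantization}

\subsection{Initial degenerations}
Let $K$ be the field of germs of meromorphic functions at $t=0$, and let $Y$ be a smooth toric variety of dimension $n$. A \emph{family of dimension $d$} in $Y$ is a closed subscheme $X\subset Y_K$ all of whose irreducible components have dimension $d$. Its equations define, over a small punctured disc, an analytic set $\XX$ of pure dimension $d+1$ with the fibers $X_t$. We put $c=n-d$. The number $\eps<1/e$ will be decreased when necessary. A substitution $t\to t^m$ changes the dequantization only by a fixed homeomorphism of $Y$ and a change of the parameter. Thus convergent Puiseux series are allowed as coefficients as well.

Let $\Arg:(\C^*)^n\to T^n=(S^1)^n$ be the argument map. We identify $\R^n\times T^n$ with $(\C^*)^n$ by $(w,\theta)\mapsto e^{-w}\theta$, where all operations are coordinate-wise. For $h=-1/\log t$ we have
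\begin{equation}\label{Dh}
D_h(z)=(-h\log|z|,\Arg z),\qquad D_h(t^wx)=e^{-w}D_h(x).
\end{equation}

For a non-zero Laurent polynomial $f$ over $K$ and $w\in\R^n$ put
\[
\ini_wf(x)=\lim_{t\to+0}t^{-\nu}f(t^wx),
\]
where $\nu\in\R$ is chosen so that the limit is a non-zero Laurent polynomial. Suppose that $X$ lies in the torus and has the ideal $I$. The polynomials $\ini_wf$, $f\in I$, generate the ideal $\ini_wI$ of the \emph{initial degeneration} $\ini_wX\subset(\C^*)^n$. The tropical variety is $\Trop X=\{w:\ini_wX\ne\emptyset\}$. We refer to~\cite{MS} for the standard properties of these notions.

\subsection{Non-singular families}
A subvariety of an algebraic torus is \emph{linear} if, in some system of monomial coordinates, it is the non-empty intersection of the torus with an affine subspace. It is \emph{quasi-linear} if it is the preimage of a linear subvariety under an isogeny of tori. Such subvarieties are smooth.

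\begin{defn}\label{ns}
A family $X$ in $Y$ is \emph{non-singular} if, for every torus orbit $O\subset Y$, every non-empty initial degeneration of the scheme $X\cap O$ is quasi-linear of codimension $c$ in $O$.
\end{defn}

\begin{ex}
Let $X\subset(\C^*)^n_K$ be a geometrically integral variety with smooth tropicalization. This means that all weights equal one and that the local fan of $\Trop X$ at each point $w$ is, up to $GL(n,\Z)$, the support of the fan of a matroid. This local fan is the tropicalization of $\ini_wX$. By~\cite[Section 4]{KP}, the scheme $\ini_wX$ is generically reduced and its reduction is linear. It suffices to consider rational $w$. Then $\ini_wX$ is a flat limit of a variety, and it is reduced by Hironaka's lemma~\cite[5.12.8]{EGA}. Thus $X$ is non-singular.
\end{ex}

\begin{ex}
The initial degenerations of a linear variety are linear. Hence the complement of any essential hyperplane arrangement gives a non-singular constant family. The main stratum of $G_{n,2}$ in the Pl\"ucker torus is also linear: for $x_{ij}=p_{ij}/(p_{in}p_{jn})$ the Pl\"ucker relations reduce to $x_{ij}+x_{jk}=x_{ik}$.
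\end{ex}

\subsection{Results from the topology of manifolds}
Manifolds in this subsection are topological. A proper surjection $H:N\to Z$ from an $m$-manifold without boundary is \emph{cellular} if each fiber has arbitrarily small open neighborhoods homeomorphic to $\R^m$. We use the following results.

\begin{enumerate}
\item[(T1)] Let $E$ be a compact metrizable space with a map to $[0,\eps]$. If $E$ is locally homeomorphic, over $[0,\eps]$, to products of manifolds with boundary and $[0,\eps]$, then $E\to[0,\eps]$ is a trivial bundle~\cite[Section 6]{S2}.
\item[(T2)] A proper locally flat isotopy of a compact manifold in a manifold is covered by an ambient isotopy~\cite[Corollary 1.4]{EK}. Boundaries are allowed. Proper means that the preimage of the boundary is the boundary. Locally flat means that the trace of the isotopy is flattened by level-preserving charts.
\item[(T3)] If $H:N\to Z$ is cellular and $Z$ is a finite-dimensional locally finite polyhedron, then $H^{-1}(U)\to U$ is a homotopy equivalence for every open $U\subset Z$~\cite{La}. If $y\in U$ and $H^{-1}(U)\cong\R^m$, then $H^{-1}(U\setminus y)\cong\R^m\setminus0$~\cite{Br}.
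\item[(T4)] A polyhedral homology $m$-manifold is a manifold if $m\le3$, or if the links of its vertices are simply connected. For $m\ge5$ see~\cite{Ca},~\cite{Ed}. For $m=4$ the links are $3$-manifolds and the Poincar\'e conjecture applies.
\item[(T5)] A cellular map between manifolds without boundary of the same even dimension is $\mathcal V$-close to a homeomorphism, for any open cover $\mathcal V$ of the target. See~\cite{S1} and, in dimension four,~\cite{Q}.
\item[(T6)] For a metric manifold without boundary and $\eta>0$ there is an open cover $\mathcal U$ with the following property. Any homeomorphism which is $\mathcal U$-close to the identity is joined to it by an isotopy moving the points less than $\eta$~\cite{Ch}.
\end{enumerate}

The proof of Theorem~\ref{main} needs only (T1) and (T2).

\section{The universal space of parameters}\label{univ}

In this section and the next one, $X$ is a family in $(\C^*)^n$ with smooth initial degenerations. Such families are called sch\"on.

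\subsection{The spaces of parameters}
We use the normal crossing compactification of a sch\"on family, see~\cite[Sections 2, 3]{HK} and also~\cite{LQ},~\cite{Gu}. After a substitution $t\to t^m$ there is a unimodular fan in $\R^n\times\R_{\ge0}$, with primitive ray generators $(v_i,m_i)$, $i\in S$, where $m_i\in\{0,1\}$, which has the properties listed below. We call $\sigma\subset S$ \emph{admissible} if it spans a cone of this fan and contains some $i$ with $m_i=1$. For such $\sigma$ let $O_\sigma$ be the corresponding orbit and put
\[
P_\sigma=\Big\{\sum_{i\in\sigma}a_iv_i:\ a_i\ge0,\ \sum_{i\in\sigma}m_ia_i=1\Big\}.
\]
\begin{itemize}
\item $\Trop X$ is the disjoint union of the relative interiors $\mathring P_\sigma$.
\item The closure $\bar\XX$ of $\XX$ in the toric variety $W$ of the fan is smooth, is proper over a small disc, and is transverse to the orbits.
\item For $w\in\mathring P_\sigma$, the variety $\ini_wX$ is the preimage of $\bar\XX\cap O_\sigma$ under the projection $(\C^*)^n\times\{1\}\to O_\sigma$.
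\end{itemize}

\begin{defn}
The closed coamoeba $F_\sigma=\overline{\Arg(\ini_wX)}\subset T^n$, where $w\in\mathring P_\sigma$, is called the \emph{space of parameters} of $P_\sigma$.
\end{defn}

Let $\sigma=\{1,\dots,k\}$ be admissible. Complete its generators to a lattice basis by vectors whose last coordinate is zero. Let $u_1,\dots,u_k$ be the first $k$ dual monomials. By transversality they are a part of a holomorphic coordinate system on $\bar\XX$ near any point of $\bar\XX\cap O_\sigma$. In such a chart
\begin{equation}\label{chart}
t=\prod_{i=1}^ku_i^{m_i},\qquad -\log|z|=-\sum_{i=1}^k(\log|u_i|)\,v_i+\beta,
\end{equation}
where $\beta$ is a continuous function with values in $\R^n$. By properness these charts cover $\bar\XX$ over $|t|\le\eps$.

\subsection{The virtual spaces of parameters}
Let $W_{\ge0}$ be the non-negative part of $W$. The multiplication $W_{\ge0}\times T^{n+1}\to W$ introduces polar coordinates along all boundary divisors. Let $M$ be the part $t\le\eps$ of the preimage of $\bar\XX$ in $W_{\ge0}\times T^n\times\{1\}$.

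By~\eqref{chart}, $M$ is a compact smooth manifold with corners of dimension $2d+1$. Apart from the level $t=\eps$, its faces are the preimages $M_i$, $i\in S$, of the boundary divisors. Their complement is
\[
M^\circ=\{(z,t):z\in X_t,\ 0<t\le\eps\}.
\]
Near a point which lies exactly on the faces $M_1,\dots,M_k$ and has $t=0$, the space $M$ has the form $[0,\delta)^k\times\R^{2d+1-k}$, with the first coordinates $r_i=|u_i|$. The map $\Arg$ extends continuously to $M$.

\begin{defn}
The space $\FF=M\cap\{t=0\}$ is called the \emph{universal space of parameters}. For an admissible $\sigma$, the subspace $\tilde F_\sigma=\bigcap_{i\in\sigma}M_i\subset\FF$ is called the \emph{virtual space of parameters} of $P_\sigma$.
\end{defn}

\begin{lem}\label{virt}
For $w\in\mathring P_\sigma$ there is a homeomorphism $\ini_wX\cong\R^{\dim P_\sigma}\times\Int\tilde F_\sigma$ which commutes with $\Arg$. Consequently, $\Arg(\tilde F_\sigma)=F_\sigma$.
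\end{lem}

\begin{proof}
The interior of the manifold with corners $\tilde F_\sigma$ consists of the pairs $(\rho,\theta)\in(O_\sigma)_{>0}\times T^n$ with $\theta\rho\in\bar\XX$. Its preimage under $\R^n_{>0}\times T^n\to(O_\sigma)_{>0}\times T^n$ is $\ini_wX$. In logarithmic coordinates the map $\R^n_{>0}\to(O_\sigma)_{>0}$ is a linear surjection whose kernel has dimension $\dim P_\sigma$. This gives the first statement. The second follows since $\tilde F_\sigma$ is compact and its interior is dense.
\end{proof}

\subsection{The space $\EE$}
Consider the subspace
\[
\EE=\bigcup_\sigma\mathring P_\sigma\times\tilde F_\sigma\subset\R^n\times\FF
\]
and the map $H(w,p)=(w,\Arg p)$ on it. Let $\tilde\DD$ be the closure in $\R^n\times M$ of the graph of the function $w=-h\log|z|$ on $M^\circ$.

\begin{prop}\label{product}
The fiber of $\tilde\DD$ over $t>0$ is $X_t$, and its fiber over $t=0$ is $\EE$. The projection $\tilde\DD\to[0,\eps]$ is a trivial bundle. In particular, $\EE$ is a $2d$-manifold homeomorphic to $X_t$.
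\end{prop}

\begin{proof}
We work in a chart $[0,\delta)^k\times\R^{2d+1-k}$ as above, with $\delta<1$. Put $\lambda_i=-1/\log r_i$, so that $\lambda_i=0$ on $M_i$. On $M^\circ$ put $a_i=-h\log r_i$. By~\eqref{chart} we have $w=\sum a_iv_i+h\beta$ and
\begin{equation}\label{model}
a_i\ge0,\qquad\lambda_i\ge0,\qquad a_i\lambda_i=h,\qquad\sum_{i=1}^km_ia_i=1.
\end{equation}
The vectors $(v_i,m_i)$ are linearly independent. Therefore we can use $a$ in place of $w$ when we take the closure of the graph.

Let $A$ be the set of all solutions $(a,\lambda,h)$ of~\eqref{model} with $h\ge0$. For a given $h$, the pair $(a_i,\lambda_i)$ is parametrized by $b_i=a_i-\lambda_i\in\R$, namely
\[
a_i=\tfrac12\Big(\sqrt{b_i^2+4h}+b_i\Big),\qquad\lambda_i=\tfrac12\Big(\sqrt{b_i^2+4h}-b_i\Big).
\]
Along a line in the $b$-space with the direction $(m_1,\dots,m_k)$, the function $\sum m_ia_i$ increases from $0$ to $\infty$, and it increases strictly where it is positive. Hence it takes the value $1$ at exactly one point, which depends continuously on the line and on $h\ge0$. Thus $A\cong\R^{k-1}\times[0,\infty)$, the last coordinate being $h$.

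In particular, the part $h>0$ is dense in $A$. So over our chart $\tilde\DD$ is the open subset of $A\times\R^{2d+1-k}$ given by $r_i<\delta$. For $h>0$ all $\lambda_i$ are positive and we get the points of $X_t$. For $h=0$ the conditions~\eqref{model} say that $w=\sum a_iv_i$, where $a_i=0$ unless $p\in M_i$. These are exactly the points $(w,p)$ of $\EE$.

To apply (T1) we compactify $\tilde\DD$. For the indices with $m_i=0$ we allow the value $a_i=b_i=+\infty$, at which $\lambda_i=0$. These indices do not enter the last equation in~\eqref{model}. A change of the chart adds to $a_i$ the product of $h$ and a continuous function on the overlap, so the enlarged charts agree. The resulting space is proper over $M$, hence compact. Locally it is the product of $[0,\eps]$ and a $2d$-manifold whose boundary consists of the added points. By (T1) it is a trivial bundle. It remains to remove the boundaries of the fibers.
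\end{proof}

\begin{rem}
The corresponding statement for $M\to[0,\eps]$ is known~\cite{NO}. We need $\tilde\DD$ because the dequantization map does not extend continuously to $M$.
\end{rem}

\begin{thm}\label{quot}
The phase tropical variety is $\Phi=\bigcup_\sigma\mathring P_\sigma\times F_\sigma$, and $H:\EE\to\Phi$ is a proper surjection. There is a proper level-preserving surjection $\tilde H:\EE\times[0,\eps]\to\DD$ which equals $H$ for $t=0$ and is a homeomorphism over $t>0$.
\end{thm}

\begin{proof}
Consider the map $\tilde\DD\to\R^n\times T^n\times[0,\eps]$ given by $(w,p)\mapsto(w,\Arg p,t(p))$. It is proper, since $M$ is compact. By~\eqref{Dh} it coincides with $D_h$ on $X_t$. The part $t>0$ is dense in $\tilde\DD$, so the image is $\DD$. Now apply Proposition~\ref{product} and Lemma~\ref{virt}.
\end{proof}

\subsection{The local structure of the map $H$}
The coefficients $a_i$ in the definition of $P_\sigma$, extended by zero, are piecewise linear functions on $\Trop X$. Fix $w\in\mathring P_\sigma$ and $i_0\in\sigma$ with $m_{i_0}=1$. The sets
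\[
V_\delta=\{w'\in\Trop X:\ |a_i(w')-a_i(w)|<\delta\ \text{ for all }i\ne i_0\}
\]
form a basis of neighborhoods of $w$.

\begin{prop}\label{preimage}
For small $\delta$ and any open $B\subset T^n$, the space $H^{-1}(V_\delta\times B)$ is homeomorphic to $\ini_wX\cap\Arg^{-1}(B)$.
\end{prop}

\begin{proof}
For small $\delta$ all $a_i$ with $i\in\sigma$ are positive on $V_\delta$. Put $N=\tilde F_\sigma\cap\Arg^{-1}(B)$. Then
\[
H^{-1}(V_\delta\times B)\cong(-\delta,\delta)^{\dim P_\sigma}\times N^+,
\]
where
\[
N^+=\{(p,a)\in N\times[0,\delta)^{S\setminus\sigma}:\ a_i=0\text{ unless }p\in M_i\}.
\]
The space $N$ is a smooth manifold with corners with the faces $N_i=N\cap M_i$, $i\notin\sigma$. The space $N^+$ is obtained from it by attaching external collars to these faces one after another.

The flow of a vector field which points inward along $N_i$ and is tangent to the other faces gives a collar of $N_i$ in $N$. Using it we obtain a homeomorphism $N\cup(N_i\times[0,\delta))\to N\setminus N_i$ which respects the other faces. By induction $N^+\cong\Int N$. The statement now follows from Lemma~\ref{virt}.
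\end{proof}

\section{The proof of Theorem~\ref{crit}}

For $d=0$ both conditions say that the map $H$ of finite sets is bijective. So we assume that $d\ge1$.

\begin{prop}\label{manifold}
If condition $(2)$ holds, then $H$ is cellular and $\Phi$ is a $2d$-manifold.
\end{prop}

\begin{proof}
By Proposition~\ref{preimage}, each $y\in\Phi$ has arbitrarily small open neighborhoods $U$ with $H^{-1}(U)\cong\R^{2d}$. Since $H$ is proper, it is cellular.

By Theorem~\ref{quot}, $\Phi$ is a closed semialgebraic subset of $\R^n\times T^n$. Hence it is a locally finite polyhedron. By (T3), the set $U$ is contractible and $U\setminus y$ is homotopy equivalent to $S^{2d-1}$. Thus $\Phi$ is a homology $2d$-manifold.

Let $d\ge2$ and let $y$ be a vertex. Choose $U$ inside the open star $C$ of $y$, and choose a smaller concentric star $C'\subset U$. The inclusion $C'\setminus y\to C\setminus y$ is a homotopy equivalence, and it factors through the simply connected space $U\setminus y$. So the link of $y$ is simply connected. By (T4), $\Phi$ is a manifold.
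\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Assume (2). We equip $\Phi$ with the metric induced from $\R^n\times T^n$. Let $\mathcal U_j$ be the cover given by (T6) for $\eta=1/j$. Choose open covers $\mathcal V_j$ of mesh less than $1/j$ such that $\mathcal V_j$ star-refines $\mathcal U_j$ and $\mathcal V_{j+1}$ refines $\mathcal V_j$. By Proposition~\ref{manifold} and (T5) there are homeomorphisms $g^{(j)}:\EE\to\Phi$ which are $\mathcal V_j$-close to $H$. Then $g^{(j+1)}(g^{(j)})^{-1}$ is $\mathcal U_j$-close to the identity.

Joining the consecutive maps by the isotopies from (T6), we obtain a continuous family of homeomorphisms $g_t:\EE\to\Phi$, $0<t\le\eps$. It stays at a bounded distance from $g_0=H$ and converges to $H$ uniformly. The map $(e,t)\mapsto(g_t(e),t)$ is a proper surjection onto $\Phi\times[0,\eps]$ with the same fibers as $\tilde H$. Therefore $\DD\cong\Phi\times[0,\eps]$ over $[0,\eps]$, which is (1).

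Assume (1). Then $\Phi\cong X_t$ is a manifold. In a trivialization, $\tilde H$ becomes a proper map $(e,t)\mapsto(g_t(e),t)$, where $g_0=H$ and $g_t$ is a homeomorphism for $t>0$. Let $N$ be a neighborhood of a fiber $H^{-1}(y)$. By properness there is a neighborhood $U\cong\R^{2d}$ of $y$ such that $g_t^{-1}(U)\subset N$ for all small $t$. Since the fiber is compact, $H^{-1}(y)\subset g_t^{-1}(U)$ for small $t>0$. Hence $H$ is cellular.

Write $y=(w,\theta)$. Let $B_\delta\subset T^n$ be the set of points at Euclidean distance less than $\delta$ from $\theta$, and put $U_\delta=\Phi\cap(V_\delta\times B_\delta)$. Then $U_\delta=\{\rho<\delta\}$ for a proper continuous semialgebraic function $\rho\ge0$ on $\Phi$ which vanishes only at $y$. By semialgebraic triviality~\cite[Section 9.3]{BCR}, for small $\delta$ the set $U_\delta$ is an open cone with the vertex $y$. Open cone neighborhoods are unique up to homeomorphism~\cite{Kw}, so $U_\delta\cong\R^{2d}$. Applying (T5) over $U_\delta$ we get $H^{-1}(U_\delta)\cong\R^{2d}$. Now Proposition~\ref{preimage} gives (2).

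Finally, let $\ini_wX=\psi^{-1}(\Lambda)$ for an isogeny $\psi$ and an affine subspace $\Lambda$. Take for $B$ a neighborhood which $\psi$ maps homeomorphically onto a product of short open arcs. Then $\psi$ identifies $\ini_wX\cap\Arg^{-1}(B)$ with the intersection of $\Lambda$ and a product of open convex sectors. This is a non-empty open convex subset of $\Lambda\cong\R^{2d}$. So a non-singular family satisfies (2).
\end{proof}

\begin{ex}
The constant curves $\{1,2\}\times\C^*$ and $\{1,2i\}\times\C^*$ in $(\C^*)^2$ are sch\"on, and neither is quasi-linear. Condition (2) fails for the first one, whose two components merge in the limit. It holds for the second one.
\end{ex}

\section{The dequantization of a linear space}

Let $L\subset\C^N$ be a linear subspace such that $L^\circ=L\cap(\C^*)^N$ is non-empty. For $0<h\le1$ put $L_h=D_h(L)$. Let $\mathcal L$ be the closure of $\bigcup_hL_h\times\{h\}$ in $\C^N\times[0,1]$. Its fiber over $h>0$ is $L_h$, and we denote its fiber over $h=0$ by $L_0$. Let $\pi:\C^N\to L$ be the orthogonal projection for the standard Hermitian product.

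\subsection{The virtual parameters of a point}
For a linear space it is convenient to use an explicit universal space of parameters. For a non-empty $I\subset\{1,\dots,N\}$ let $x_I$ be the projection of $x$ to $\C^I$, and let $S_I$ be the unit sphere of the subspace $\{x_I:x\in L\}$. Let $\FF_L$ be the closure of the image of the map
\[
\xi:L^\circ\to\prod_IS_I,\qquad\xi^I(x)=x_I/\|x_I\|_2.
\]
This compact space is a spherical version of the wonderful model~\cite{DP}.

\begin{defn}
A point $\xi=(\xi^I)\in\FF_L$ is a \emph{virtual parameter} of $y\in L_0$ if there are sequences $x^{(m)}\in L^\circ$ and $h_m\to0$ such that $D_{h_m}(x^{(m)})\to y$ and $\xi(x^{(m)})\to\xi$.
\end{defn}

Every $y\in L_0$ has a virtual parameter, since $L^\circ$ is dense in $L$ and $\FF_L$ is compact. In general it is not determined by $y$.

\begin{lem}\label{cert}
Let $\xi$ be a virtual parameter of $y$, and let $r=\max_{i\in I}|y_i|>0$. If $\xi^I_j\ne0$, then $y_j=r\,\xi^I_j/|\xi^I_j|$.
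\end{lem}

\begin{proof}
The ratios $|x^{(m)}_j|/\max_{i\in I}|x^{(m)}_i|$ have a positive limit. So their $h_m$-th powers tend to $1$, which means that $|y_j|=r$. The argument of $x^{(m)}_j$ converges both to that of $y_j$ and to that of $\xi^I_j$.
\end{proof}

\begin{prop}\label{inj}
The projection $\pi$ is injective on $L_0$.
\end{prop}

\begin{proof}
Suppose that $y,y'\in L_0$ are distinct and $y-y'\in L^\perp$. Let $I=\{j:y_j\ne y'_j\}$. Interchanging the points if necessary, we may assume that
\[
r=\max_{i\in I}|y_i|\ge\max_{i\in I}|y'_i|.
\]
Then $r>0$. Let $\xi$ be a virtual parameter of $y$. The vector $\xi^I$ is the projection of a vector from $L$, and $y-y'$ is supported on $I$. Using Lemma~\ref{cert} we obtain
\[
0=\re\sum_{j\in I}(y_j-y'_j)\overline{\xi^I_j}=\sum_{j:\ \xi^I_j\ne0}\frac{|\xi^I_j|}{r}\big(r^2-\re(y'_j\bar y_j)\big).
\]
In each summand $|y_j|=r$, $|y'_j|\le r$ and $y'_j\ne y_j$, so each summand is positive. The sum is not empty, since $\xi^I$ is a unit vector. This is a contradiction.
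\end{proof}

\subsection{The space $L_0$ as a graph}

\begin{thm}\label{linear}
The map $\pi\times\mathrm{id}:\mathcal L\to L\times[0,1]$ is a homeomorphism. Consequently, there is an isotopy $\Psi_h$, $0\le h\le1$, of $\C P^{N-1}$ such that $\Psi_1=\mathrm{id}$ and $\Psi_h(\mathbb P(L))=\mathbb P(L_h)$.
\end{thm}

\begin{proof}
Let $h>0$ and $p=1+1/h\ge2$. The map $D_h^{-1}(y)=(|y_j|^{p-2}y_j)_j$ is the real gradient of the strictly convex proper function $\frac1p\sum|y_j|^p$. On each affine space $x+L^\perp$, $x\in L$, this function has exactly one critical point, namely its minimum. A point $y$ is critical if and only if $D_h^{-1}(y)\in L$. Hence $\pi:L_h\to L$ is bijective, and for $y\in L_h$
\[
\|y\|_\infty\le\|y\|_p\le\|\pi y\|_p\le\|\pi y\|_2.
\]
The inequality $\|y\|_\infty\le\|\pi y\|_2$ extends to $\mathcal L$ by continuity, so $\pi\times\mathrm{id}$ is proper on $\mathcal L$. Its image is closed and dense, so it is surjective. By Proposition~\ref{inj} it is injective. Thus it is a homeomorphism.

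Write its inverse as $(x,h)\mapsto(s_h(x),h)$. All $L_h$ are invariant under the multiplication by $\C^*$, so $s_h$ commutes with this multiplication. Put
\[
\Psi_h(x+x')=s_h(x)+x',\qquad x\in L,\ x'\in L^\perp.
\]
This is a $\C^*$-equivariant homeomorphism of $\C^N$ with the inverse $y\mapsto y-s_h(\pi y)+\pi y$. It depends continuously on $h\in[0,1]$, and it induces the required isotopy.
\end{proof}

\begin{rem}
The point $s_h(x)$ is the error of the best $\ell_p$-approximation of $x$ by vectors from $L^\perp$. The passage $p\to\infty$ is known as the P\'olya algorithm, and over $\R$ its pointwise convergence is a theorem of Descloux~\cite{De}. What we need here is the joint continuity in $(x,h)$ over $\C$.
\end{rem}

\begin{ex}
Let $L=\{x_1+x_2+x_3=0\}$. Then $L^\perp=\C\cdot(1,1,1)$, and $L_0$ consists of the triples of points in $\C$ whose smallest enclosing disc is centered at zero. Thus the phase tropical line $\mathbb P(L_0)$ is the $2$-sphere of triangles considered up to direct similarity. The acute triangles form the two open triangles of the coamoeba. The obtuse triangles form the three discs which lie over the rays of the tropical line.
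\end{ex}

\section{The proof of Theorem~\ref{main}}

\subsection{Local triviality}
Let $Y$ be a smooth compact toric variety. The space $\hat Y=Y_{\ge0}\times T^n$ is a compact manifold with boundary whose interior is $(\C^*)^n$. We treat $Y'=Y$ and $Y'=\hat Y$ simultaneously. An orbit $O\subset Y$ of dimension $m=n-k$ is given by $u=0$ in a chart $\C^k\times(\C^*)^m$ with the coordinates $(u,z)$. The corresponding chart of $Y'$ is $\Pi^k\times(\C^*)^m$, where $\Pi=\C$ or $\Pi=[0,\infty)\times S^1$, respectively. The maps $D_h$ act on $Y'$. We define $\DD'\subset Y'\times[0,\eps]$ in the same way as $\DD$, using the preimages of $X_t$ in $Y'$.

\begin{prop}\label{local}
Let $X$ be a non-singular family in $Y$, and let $(q,0)\in\DD'$ lie over the orbit $O$. There are a projective subspace $\mathbb P(L)\subset\C P^m$ of codimension $c$, a neighborhood $U$ of $(q,0)$ in $Y'\times[0,\eps]$, and an open embedding
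\[
\Theta:U\to\Pi^k\times\C P^m\times[0,\eps]
\]
which preserves the first and the last coordinate, such that
\[
\DD'\cap U=\Theta^{-1}\big(\Pi^k\times\mathbb P(L)\times[0,\eps]\big).
\]
\end{prop}

\begin{proof}
Let $e^{-w}\theta$ be the $z$-coordinate of $q$. We proceed in three steps.

\emph{Step 1. The equations.} Substitute $z=t^wx$. An element $g(x)$ of the ideal of $\ini_w(X\cap O)$ is a finite sum $\sum g_j(x)\ini_wf_j(0,\cdot)$, where $f_j(u,z)$ belong to the ideal of $X$ in our chart. For suitable real $\nu_j$ we obtain a function
\[
\sum g_j(x)\,t^{-\nu_j}f_j(u,t^wx)=g(x)+e(u,x,t)
\]
which vanishes on $\XX$ and is holomorphic for $t$ near the positive axis. Here $e$ is a finite sum of monomials in $u,x$ with coefficients depending on $t$. For some $\gamma,C>0$, the coefficients of the monomials without $u$ are $O(t^{2\gamma})$, and the other coefficients are $O(t^{-C})$.

Choose $R$ large and $\delta\in(0,\gamma)$ small. Then $e$ and its first derivatives in $x$ are $O(t^\gamma)$ uniformly on the region
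\begin{equation}\label{region}
|u_i|<t^R,\qquad t^\delta<|x_j|<t^{-\delta}.
\end{equation}
By~\eqref{Dh}, the dequantization takes this region to a neighborhood of $q$ which does not depend on $t$. If $\ini_w(X\cap O)$ were empty, we could take $g=1$. Then $X_t$ would miss the region for all small $t$, contrary to $(q,0)\in\DD'$.

Therefore $\ini_w(X\cap O)=\psi^{-1}(\Lambda)$. Here $\psi$ is an isogeny and $\Lambda=\ell^{-1}(0)$ for a surjective affine map $\ell:\C^m\to\C^c$. Apply the above construction to the components of $\ell\circ\psi$. From now on we use $x=\psi(t^{-w}z)$ as the coordinates, and we add to~\eqref{region} the condition that $\Arg x$ belongs to a product of short arcs around $\psi(\theta)$. On this sector we take the branch of $\psi^{-1}$ which passes through $\theta$. After the dequantization the change of coordinates becomes the local homeomorphism $y\mapsto\psi(e^wy)$, which does not depend on $t$. We obtain a map
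\[
F(u,x,t)=\ell(x)+e(u,x,t)\in\C^c
\]
which vanishes on $\XX$. The monomials in $e$ now have rational exponents in $x$. For suitable $R$ and $\delta$ the same estimates hold on the new region. They also hold on its convex hull, on which $|x_j|>t^\delta/2$.

\emph{Step 2. The straightening.} Let $J:\C^c\to\C^m$ be a right inverse of the linear part of $\ell$. Put
\[
\chi_{u,t}(x)=x+Je(u,x,t),\qquad\text{so that}\qquad F=\ell\circ\chi_{u,t}.
\]
For small $t$ the derivative of $Je$ in $x$ has norm less than $1/2$ on the convex hull of the region. Hence $\chi_{u,t}$ is injective and has an invertible derivative. Moreover, uniformly on the region,
\begin{equation}\label{ratio}
\chi_{u,t}(x)_j/x_j=1+O(t^{\gamma-\delta}).
\end{equation}
In the dequantized coordinates $u'=D_h(u)$, $y=D_h(x)$ define
\[
\Xi(u',y,t)=\big(u',D_h(\chi_{u,t}(x)),t\big)\quad\text{for }t>0,\qquad\Xi(u',y,0)=(u',y,0).
\]
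This map is defined on a neighborhood $U$ of $(q,0)$ and is injective. It is continuous at $t=0$ by~\eqref{ratio}, since $D_h$ is multiplicative.

The map $\Xi$ is also open. Indeed, for fixed $(u',t)$ it embeds a small closed ball in the $y$-space, with degree $\pm1$ at the image of the center. This degree does not change when $(u',t)$ and the target point are slightly moved.

Let $\mathbb P(L)\subset\C P^m$ be the closure of $\Lambda$, and let $\Psi_h$ be the isotopy from Theorem~\ref{linear}. Let $\Theta$ be $\Xi$ followed by $\Psi_h^{-1}$ in the second coordinate. It is an open embedding. Put
\[
\mathcal Z=\Theta^{-1}\big(\Pi^k\times\mathbb P(L)\times[0,\eps]\big).
\]
The part $\mathcal Z_+$ of $\mathcal Z$ with $t>0$ is the dequantization of the zero set of $F$. Since $\mathcal Z$ is closed in $U$, it contains $\DD'\cap U$.

\emph{Step 3. The equality $\DD'\cap U=\mathcal Z$.} By the product form of $\mathcal Z$, the set $\mathcal Z_+$ is dense in $\mathcal Z$, and we can shrink $U$ so that $\mathcal Z_+$ is connected. The set $\DD'\cap\mathcal Z_+$ is closed in $\mathcal Z_+$, and it is non-empty because $(q,0)\in\DD'$.

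It is open as well. Indeed, $F$ has rank $c$ in $x$. So near a point of $\XX$ with $t>0$ the equation $F=0$ defines a complex manifold of dimension $d+1$. This manifold contains the analytic set $\XX$ of pure dimension $d+1$, and hence they coincide near that point. Thus $\mathcal Z_+\subset\DD'$, and taking the closure we obtain the statement.
\end{proof}

\begin{rem}\label{orbits}
The proof shows that $X_t$ is smooth and transverse to the orbits for small $t>0$. Since $\Theta$ preserves the first coordinate, it also shows that $\Phi\cap O$ is the phase tropical variety of the family $X\cap O$.
\end{rem}

\begin{cor}\label{compact}
Let $X$ be a non-singular family in $Y$. For small $\eps$ the fibers of $\DD'$ are locally flat $2d$-dimensional submanifolds of $Y'$, and they are the images of the fiber over zero under an ambient isotopy of $Y'$.
\end{cor}

\begin{proof}
The space $\DD'$ is compact. Hence, for small $\eps$, it is covered by the neighborhoods from Proposition~\ref{local}. By (T1) it is a trivial bundle over $[0,\eps]$. A trivialization is an isotopy of a compact manifold in $Y'$. The charts $\Theta$ show that this isotopy is proper and locally flat. It remains to apply (T2).
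\end{proof}

\subsection{The compactification of a non-singular family}

\begin{lem}\label{factor}
If a quasi-linear variety $Z\subset(\C^*)^n$ is invariant under a subtorus $Q_0$, then $Z/Q_0$ is quasi-linear in $(\C^*)^n/Q_0$.
\end{lem}

\begin{proof}
Let $Z=\psi^{-1}(\Lambda^\circ)$, where $\Lambda^\circ$ is linear. The subtorus $Q=\psi(Q_0)$ preserves $\Lambda^\circ$, and $\psi$ induces an isogeny of the quotient tori. So it suffices to show that $\Lambda^\circ/Q$ is linear.

Let $L\subset\C^{n+1}$ be the span of $\{1\}\times\Lambda^\circ$. Divide the coordinates $x_0,\dots,x_n$ into blocks $E_0,\dots,E_s$ according to the weights of $Q$. Then $L$ is the direct sum of its intersections with the spaces $\C^{E_j}$. Choose $e_j\in E_j$ with $e_0=0$. Take as new monomial coordinates $x_{e_1},\dots,x_{e_s}$ and the ratios $x_i/x_{e_j}$, $i\in E_j\setminus\{e_j\}$. Then $\Lambda^\circ=(\C^*)^s\times\Lambda_1^\circ$, where $\Lambda_1^\circ$ is given by affine equations in the ratios. The torus $Q$ lies in the first factor, and the statement follows.
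\end{proof}

\begin{prop}\label{closure}
If $X$ is a non-singular family in $(\C^*)^n$, then its closure $\bar X$ in some smooth compact toric variety is a non-singular family.
\end{prop}

\begin{proof}
Let $I$ be the ideal of $X$. Denote by $\ini^0_v$ the initial forms for the trivial valuation on $K$. A universal Gr\"obner basis of the homogenization of $I$ gives a finite set $\mathcal G\subset I$ such that, for every $v$, the forms $\ini^0_vg$, $g\in\mathcal G$, generate $\ini^0_vI$. Let $Y$ be given by a complete unimodular fan which refines the normal fans of the Newton polytopes of all $g\in\mathcal G$.

Fix a $k$-dimensional cone of this fan, with the chart $(u,z)$ and the orbit $O=\{u=0\}$. Let $v$ be in its relative interior. After a multiplication by a monomial, each $g\in\mathcal G$ is a polynomial in $u$ and $\ini_v^0g=g(0,z)$. Conversely, if $f\in I$ is a polynomial in $u$, then $f(0,z)$ is zero or equals $\ini_v^0f$. Thus $\ini_v^0I$ is the ideal of $(\C^*)^k\times(\bar X\cap O)$.

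For fixed $w$ and large $R$ we have
\begin{equation}\label{iter}
\ini_w(\ini_v^0I)=\ini_{w+Rv}I.
\end{equation}
To see this, pass to the homogeneous ideals. The left side is generated by finitely many forms $\ini_w(\ini_v^0f)$, and each of them equals $\ini_{w+Rv}f$ for large $R$. This gives one inclusion. The two sides have the same Hilbert function~\cite[Section 2.4]{MS}, so they coincide.

Taking $w=(0,w')$ in~\eqref{iter}, we see that $(\C^*)^k\times\ini_{w'}(\bar X\cap O)$ is an initial degeneration of $X$. By Lemma~\ref{factor}, $\ini_{w'}(\bar X\cap O)$ is empty or quasi-linear of codimension $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For compact $Y$ apply Corollary~\ref{compact} with $Y'=Y$. For a family in $(\C^*)^n$ take the compactification from Proposition~\ref{closure}, apply Corollary~\ref{compact} with $Y'=\hat Y$, and restrict the isotopy to the interior of $\hat Y$. In both cases $\Phi$ is ambient isotopic to $\Phi_t$. The maps $D_s$, $h\le s\le1$, give an ambient isotopy between $\Phi_t$ and $X_t$.
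\end{proof}

\section{The complete intersections in $\C P^n$}

In the notation of Corollary~\ref{ci}, let $X\subset\C P^n_K$ be given by the equations
\[
f_i=\sum_a\zeta_{ia}t^{\nu_{ia}}z^a=0,\qquad1\le i\le c.
\]
All monomials are present, so no $f_i$ vanishes identically on an orbit $O$. For a weight $w$ on $O$, let $A_i$ be the set of the exponents in $\ini_w(f_i|_O)$, and choose $a_i\in A_i$. Then
\[
\langle w,a-a_i\rangle=\nu_{ia_i}-\nu_{ia}\qquad\text{for }a\in A_i.
\]
So a linear dependence among the vectors
\begin{equation}\label{vectors}
a-a_i,\qquad a\in A_i\setminus\{a_i\},\quad1\le i\le c,
\end{equation}
gives a non-trivial linear relation among the numbers $\nu_{ia}$. There are finitely many possible collections~\eqref{vectors}. Therefore, if $(\nu_{ia})$ avoids finitely many hyperplanes, the vectors~\eqref{vectors} are linearly independent for all $O$ and $w$. We assume that this is the case.

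\begin{lem}\label{cins}
The scheme $X$ is a non-singular family of dimension $n-c$, and $\ini_w(X\cap O)$ is given by the equations $\ini_w(f_i|_O)=0$, $1\le i\le c$.
\end{lem}

\begin{proof}
Let $Z$ be the scheme defined by these equations. It contains $\ini_w(X\cap O)$, and it is empty if some $A_i$ has one element. Otherwise, complete the vectors~\eqref{vectors} to a rational basis consisting of characters of $O$. This basis defines an isogeny $\psi$. Up to monomial factors, the equations of $Z$ are the pullbacks of affine equations in disjoint groups of coordinates. Thus $Z$ is quasi-linear of codimension $c$.

By the implicit function theorem each point of $Z$ is a limit of points of $t^{-w}(X_t\cap O)$, so it belongs to $\ini_w(X\cap O)$. Since $Z$ is reduced, the two schemes coincide. It follows that $\dim X\le n-c$. Every component of $X$ has dimension at least $n-c$, since $X$ is given by $c$ equations.
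\end{proof}

\begin{proof}[Proof of Corollary~\ref{ci}]
By Lemma~\ref{cins}, Theorem~\ref{main} and Remark~\ref{orbits}, for small $t>0$ the variety $X_t$ is a smooth complete intersection which is ambient isotopic to $\Phi$. The smooth complete intersections of a given multidegree form a connected family, so they are all ambient isotopic.

It remains to identify $\Phi$. By Remark~\ref{orbits} and Theorem~\ref{quot}, a point $y=e^{-w}\theta\in O$ belongs to $\Phi$ if and only if $\theta$ lies in the closed coamoeba of $Z=\ini_w(X\cap O)$. By the proof of Lemma~\ref{cins}, $Z$ is empty or is the preimage under $\psi$ of a product of hyperplanes and a torus. The closed coamoeba of the hyperplane $x_1+\dots+x_s=0$ consists of the tuples of unit numbers whose convex hull contains zero. Hence $y\in\Phi$ if and only if, for every $i$, zero lies in the convex hull of the numbers $\zeta_{ia}\theta^a$, $a\in A_i$. The set $A_i$ indexes exactly the numbers of largest modulus among $\zeta_{ia}e^{-\nu_{ia}}y^a$, which completes the proof.
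\end{proof}

\begin{rem}
The condition in Corollary~\ref{ci} says that $y$ is a common zero of the polynomials with the coefficients $\zeta_{ia}e^{-\nu_{ia}}$ over Viro's complex tropical hyperfield~\cite{V1}. Thus these generic systems of equations over the hyperfield have the same embedded topology as generic systems of the same degrees over $\C$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, {\sl Real Algebraic Geometry}, Springer, 1998.

\bibitem{Br} M.~Brown, {\em A proof of the generalized Schoenflies theorem}, Bull. Amer. Math. Soc. {\bf 66} (1960), 74--76.

\bibitem{BT} V.~M.~Buchstaber and S.~Terzi\'c, {\em Toric topology of the complex Grassmann manifolds}, Moscow Math. J. {\bf 19} (2019), 397--463.

\bibitem{Ca} J.~W.~Cannon, {\em Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. {\bf 110} (1979), 83--112.

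\bibitem{Ch} A.~V.~\v Cernavski\u\i, {\em Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sbornik {\bf 79} (1969), 307--356.

\bibitem{DP} C.~De Concini and C.~Procesi, {\em Wonderful models of subspace arrangements}, Selecta Math. {\bf 1} (1995), 459--494.

\bibitem{De} J.~Descloux, {\em Approximations in $L^p$ and Chebyshev approximations}, J. Soc. Indust. Appl. Math. {\bf 11} (1963), 1017--1026.

\bibitem{Ed} R.~D.~Edwards, {\em The topology of manifolds and cell-like maps}, Proc. Internat. Congress of Mathematicians (Helsinki, 1978), 111--127.

\bibitem{EK} R.~D.~Edwards and R.~C.~Kirby, {\em Deformations of spaces of imbeddings}, Ann. of Math. {\bf 93} (1971), 63--88.

\bibitem{EH} Y.~El Maazouz and P.~A.~Helminck, preprint on angle sets and generalized pair-of-pants decompositions (cited from memory; not used in the proofs).

\bibitem{EGA} A.~Grothendieck, {\em \'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES {\bf 24} (1965).

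\bibitem{Gu} W.~Gubler, {\em A guide to tropicalizations}, Contemp. Math. {\bf 589} (2013), 125--189.

\bibitem{HK} D.~Helm and E.~Katz, {\em Monodromy filtrations and the topology of tropical varieties}, Canad. J. Math. {\bf 64} (2012), 845--868.

\bibitem{KN} K.~Kato and C.~Nakayama, {\em Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\C$}, Kodai Math. J. {\bf 22} (1999), 161--186.

\bibitem{KP} E.~Katz and S.~Payne, {\em Realization spaces for tropical fans}, Abel Symposia {\bf 6}, Springer, 2011, 73--88.

\bibitem{KZ} G.~Kerr and I.~Zharkov, {\em Phase tropical hypersurfaces}, Geom. Topol. {\bf 22} (2018), 3287--3320.

\bibitem{KiN} Y.~R.~Kim and M.~Nisse, {\em A natural topological manifold structure of phase tropical hypersurfaces}, J. Korean Math. Soc. {\bf 58} (2021), 451--471.

\bibitem{Kw} K.~W.~Kwun, {\em Uniqueness of the open cone neighborhood}, Proc. Amer. Math. Soc. {\bf 15} (1964), 476--479.

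\bibitem{La} R.~C.~Lacher, {\em Cell-like mappings. I}, Pacific J. Math. {\bf 30} (1969), 717--731.

\bibitem{LQ} M.~Luxton and Z.~Qu, {\em Some results on tropical compactifications}, Trans. Amer. Math. Soc. {\bf 363} (2011), 4853--4876.

\bibitem{MS} D.~Maclagan and B.~Sturmfels, {\sl Introduction to Tropical Geometry}, Graduate Studies in Mathematics 161, Amer. Math. Soc., 2015.

\bibitem{Mi} G.~Mikhalkin, {\em Decomposition into pairs-of-pants for complex algebraic hypersurfaces}, Topology {\bf 43} (2004), 1035--1065.

\bibitem{NO} C.~Nakayama and A.~Ogus, {\em Relative rounding in toric and logarithmic geometry}, Geom. Topol. {\bf 14} (2010), 2189--2241.

\bibitem{NS} M.~Nisse and F.~Sottile, {\em Non-Archimedean coamoebae}, Contemp. Math. {\bf 605} (2013), 73--91.

\bibitem{Q} F.~Quinn, {\em Ends of maps. III: dimensions 4 and 5}, J. Differential Geom. {\bf 17} (1982), 503--521.

\bibitem{RZ} H.~Ruddat and I.~Zharkov, {\em Tailoring a pair of pants}, Adv. Math. {\bf 381} (2021), 107622.

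\bibitem{SM} M.~A.~Sergeev and S.~O.~Malygin, {\em Chow quotient in toric topology}, arXiv:2612.07402.

\bibitem{S1} L.~C.~Siebenmann, {\em Approximating cellular maps by homeomorphisms}, Topology {\bf 11} (1972), 271--294.

\bibitem{S2} L.~C.~Siebenmann, {\em Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. {\bf 47} (1972), 123--163.

\bibitem{St} B.~Sturmfels, {\em Viro's theorem for complete intersections}, Ann. Scuola Norm. Sup. Pisa {\bf 21} (1994), 377--386.

\bibitem{V1} O.~Viro, {\em Hyperfields for tropical geometry I. Hyperfields and dequantization}, arXiv:1006.3034.

\bibitem{V2} O.~Viro, {\em On basic concepts of tropical geometry}, Proc. Steklov Inst. Math. {\bf 273} (2011), 252--282.

\bibitem{Z} I.~Zharkov, {\em Tailoring a pair of pants: the phase tropical version}, preprint, 2020.

\end{thebibliography}

\end{document}
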